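\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\e}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\ddt}{\tfrac{d}{dt}}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\Rea}{Re}
\DeclareMathOperator{\Ima}{Im}

\title{Inelasticity of two-soliton collisions for the Benjamin equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Simulations have long indicated that two solitary waves of the Benjamin equation do not emerge intact
from a collision. We prove this without a small parameter. Take two ground states whose speeds avoid a
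discrete set, the faster of which outruns all linear waves. We construct a solution that converges to their sum
as $t\to-\infty$. We then show that no such solution converges to the sum of these two waves, or of any other
such pair, as $t\to+\infty$. The proof computes the low-frequency expansion of the solution from each end of
time. The two expansions can agree only if an explicit positive definite quadratic form vanishes.
\end{abstract}

\section{Introduction}\label{sec1}

This paper concerns Benjamin's model of long interfacial waves with surface tension \cite{Ben},
\begin{equation}\label{orig}
u_t=-\alpha u_x+\beta|D|u_x+\gamma u_{xxx}-\delta(u^2)_x,\qquad x\in\R,
\end{equation}
where $|D|$ is the multiplier with symbol $|\xi|$, $\beta,\gamma>0$ and $\delta\neq0$. With $k=\beta/(2\gamma)$,
the substitution $u=-\gamma k^2\delta^{-1}\tilde u(\gamma k^3t,k(\alpha t-x))$ removes all parameters and gives
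\begin{equation}\label{B}
u_t=\partial_x(\T u-u^2),\qquad \T=-\partial_x^2-2|D|.
\end{equation}
This equation conserves $\int u^2$ and $E(u)=\int(\frac12u\T u-\frac13u^3)$, and it is invariant under
$u(t,x)\mapsto u(-t,-x)$. The group velocity of its linear waves is at most $4/3$. Its solitary waves $Q(x-ct)$ solve
\begin{equation}\label{prof}
(\T+c)Q=Q^2,\qquad c>1 .
\end{equation}

The Cauchy problem is globally well-posed in $L^2$ and in $H^1$ \cite{Lina}. Solitary waves exist for every
$c>1$, and their tails decay like $x^{-2}$ \cite{Ben,ChBo}. Their stability is studied in
\cite{ABR,Ang,ADM1,ADM2,HSS}. Much less is known about solutions with several waves. The survey \cite{KLPS}
lists even their existence as an open question.

Collisions have been explored numerically. Kalisch and Bona \cite{KaBo} and Dougalis, Dur\'an and Mitsotakis
\cite{DDM} found that they leave a small dispersive tail. Shindin, Parumasur and Aluko \cite{SPA} observed the
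same effect with a rational spectral method on the whole line, which is designed for algebraic tails.
To our knowledge, the effect has not been proved for any pair of speeds.

For the quartic KdV equation, Martel and Merle proved inelasticity when the speeds are very different
\cite{MM1}, when they are nearly equal \cite{MM2}, and in an explicit range of ratios \cite{MM3}. Mu\~noz \cite{Mun}
treated general nonlinearities, for small waves of very different sizes. The closest work to ours is \cite{MM3} and
the paper \cite{MM4} on the energy-critical wave equation in dimension five. There the collision itself is never
described, and the defect is read from the far field of the solution. We follow this idea.

Our result is as follows. Let $Q_c$ be the ground state of \eqref{prof}, and put
\begin{equation}\label{MI}
M(c)=\int Q_c^2,\qquad I(c)=\int Q_c=\frac{M(c)}{c},\qquad
\mathcal E=\{c>1:\ M'(c)I'(c)=0\}.
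\end{equation}
The set $\mathcal E$ is bounded and can accumulate only at $c=1$. Take any speeds $c_1>c_2>1$ outside
$\mathcal E$ with $c_1>4/3$. \emph{Then \eqref{B} has a solution that converges in $H^1$ to the sum of the two
waves as $t\to-\infty$. No such solution converges, as $t\to+\infty$, to a sum of translates of these two waves,
or of any other pair of the same kind} (Theorem~\ref{main} and Corollary~\ref{cor}). We assume neither a rate of
convergence nor stability of the waves. The condition $c_1>4/3$ holds in both collisions computed in \cite{SPA},
where the normalized speeds are about $(3.32,1.11)$ and $(3.99,1.11)$.

The mechanism is the following. Through its tail, each wave changes the speed of the other by $O(t^{-2})$.
If $I'\ne0$, the volume of the wave changes too, and the difference is carried by a shelf\footnote{Shelves are
familiar from the perturbation theory of KdV solitons \cite{KnNe}.} of size $|x|^{-3}$. The shelf alone gives no
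contradiction, because the phase shifts of the waves can compensate for it. However, this compensation
determines the shifts. One order later, a logarithmic term in the Fourier transform of $u$ imposes a further
condition, and we show that it is a positive definite quadratic form in the strengths of the shelves.

Section~\ref{sec2} collects facts about solitary waves, one of which is proved in Appendix~\ref{app}.
Section~\ref{sec3} constructs two-soliton solutions and shows that every such solution converges at the rate $t^{-2}$.
The low-frequency expansion is derived in Section~\ref{sec4}, and the main theorem in Section~\ref{sec5}.
Section~\ref{sec6} lists what remains open.

\section{Preliminaries}\label{sec2}

\paragraph{Notation.}
We write $\hat f(\xi)=\int e^{-ix\xi}f\,dx$. The symbols $\ip{\cdot}{\cdot}$ and $\|\cdot\|$ refer to $L^2(\R)$.
The symbol of $\partial_x\T$ is $i\Omega$, where
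\[
\Omega(\xi)=\xi^3-2\xi|\xi|,\qquad \Omega'(\xi)=3\xi^2-4|\xi|\ge-\tfrac43 .
\]
A solution is always a real solution in $C(\R,H^1)$ given by \cite{Lina}. Differential inequalities are proved for
smooth solutions. They extend to $H^1$, in integrated form, by continuous dependence on the data.

\paragraph{Solitary waves.}
The following lemma defines $Q_c$. It is proved in Appendix~\ref{app}.

\begin{lemma}\label{lm:Q}
For each $c>1$, equation \eqref{prof} has exactly one nonzero real solution $Q_c\in H^1$ with $\hat Q_c\ge0$.
It is even and depends analytically on $c$. The operator $L_c=\T+c-2Q_c$ has one negative eigenvalue, which is
simple. It is nonnegative on odd functions, and its kernel is spanned by $Q_c'$. The set $\mathcal E$ is bounded
and has no accumulation point in $(1,\infty)$.
\end{lemma}

Replacing $\hat f$ by $|\hat f|$ does not increase $\ip{(\T+c)f}{f}/(\int f^3)^{2/3}$. Hence $Q_c$ is a ground state
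in the variational sense of \cite{ChBo}. These are also the waves computed in \cite{SPA} by continuation from the
KdV soliton. The function $\Lambda_c=\partial_cQ_c$ satisfies
\begin{equation}\label{Lam}
L_c\Lambda_c=-Q_c,\qquad \ip{Q_c}{\Lambda_c}=\tfrac12M'(c),\qquad M'=I+cI'.
\end{equation}

Let $\mathcal A$ be the class of functions whose Fourier transform agrees with a Schwartz function on each of the
half-lines $\pm\xi>0$. It is closed under differentiation and convolution. Write $[f]$ for the jump of $f$ at
the origin. Integration by parts shows that every $g\in\mathcal A$ has the asymptotic expansion
\begin{equation}\label{asy}
g(x)\sim\frac1{2\pi}\sum_{n\ge0}\frac{i^{n+1}[\hat g^{(n)}]}{x^{n+1}},\qquad |x|\to\infty .
\end{equation}
Only even powers occur if $g$ is even, and only odd powers if $g$ is odd.

\begin{lemma}\label{lm:tail}
The functions $Q_c$, $xQ_c$ and $\Lambda_c$ belong to $\mathcal A$. Moreover $\int\Lambda_c=I'(c)$ and, with
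$a(c)=2I(c)/(\pi c)$,
\begin{equation}\label{tail}
\hat Q_c(\xi)=I(c)\Bigl(1+\frac{2|\xi|}{c}\Bigr)+O(\xi^2),\qquad Q_c(x)=-\frac{a(c)}{x^2}+O(x^{-4}).
\end{equation}
\end{lemma}

\begin{proof}
Let $X_n$ consist of the functions whose derivatives of order at most $n$ on $\R\setminus\{0\}$ are integrable
against every polynomial weight. The identity $(f*g)'=f'*g+[f]g$ and induction give
$X_{\max(n,1)}*X_n\subset X_{n+1}$.

The profile $Q=Q_c$ lies in $H^\infty$ and is $O(x^{-2})$ \cite{ChBo}. With $m=\xi^2-2|\xi|+c$ we have
$\hat Q=\widehat{Q^2}/m=\hat Q*\hat Q/(2\pi m)$. The first formula gives $\hat Q'\in L^1$, and also \eqref{tail}
once \eqref{asy} is available. The derivative of the second formula improves the weight on $\hat Q'$ by two powers
at each iteration. So $\hat Q\in X_1$, and then $\hat Q\in X_n$ for all $n$. Since $\hat Q$ is continuous,
$xQ\in\mathcal A$. Finally, $\hat\Lambda_c\in X_0$ solves $m\hat\Lambda_c=\pi^{-1}\hat Q*\hat\Lambda_c-\hat Q$.
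Hence it lies in every $X_n$, and $c\hat\Lambda_c(0)=M'-I$.
\end{proof}

We do not know that $M'>0$ for all speeds, so we allow both signs. The unstable mode in the next lemma is of the
kind found in \cite{Lin}. Here it has a short construction.

\begin{lemma}\label{lm:coer}
Let $M'(c)\neq0$. There is a set $\mathcal V_c\subset H^\infty$ such that
\[
\|f\|_{H^1}^2\le C\ip{L_cf}{f}+C'\Bigl(\ip{f}{Q_c'}^2+\sum_{V\in\mathcal V_c}\ip fV^2\Bigr),\qquad f\in H^1 .
\]
If $M'(c)>0$, then $\mathcal V_c=\{Q_c\}$. If $M'(c)<0$, then $\mathcal V_c=\{V^+,V^-\}$, where $V^\pm\neq0$,
$\ip{V^\pm}{Q_c'}=0$ and $L_c\partial_xV^\pm=\mp\lambda V^\pm$ for some $\lambda>0$.
\end{lemma}

\begin{proof}
It suffices to find $Y$ with $\ip{LY}Y<0$ and $LY\in\operatorname{span}\mathcal V_c$. Indeed, $L$ is then positive
definite on $\{LY,Q'\}^\perp$ by Lemma~\ref{lm:Q}, and it is a compact perturbation of a coercive form.
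If $M'>0$, take $Y=\Lambda_c$.

If $M'<0$, the form of $L$ is negative at $Q-2(M/M')\Lambda_c$, which is even and orthogonal to $Q$. Such functions
are $H^1$-limits of functions $\partial_xLh$ with $h\in H^4$ odd and $h\perp Q'$. Minimize $\ip{LY}Y$ over
$Y=\partial_xLh$, with $h$ as above and $\ip{Lh}h\le1$. The constraint bounds $h$ in $H^1$, hence $Y$ in $H^{-2}$.
So minimizing sequences are bounded in $H^4$, and weak lower semicontinuity gives a minimizer, with value
$-\lambda^2<0$. It satisfies $L(\partial_xLY-\lambda^2h)=0$. After adding a multiple of $Q'$ to $h$, we have
$\partial_xLY=\lambda^2h$, and so $h\in H^\infty$. Put $V^\pm=L(h\mp\lambda^{-1}Y)$.
\end{proof}

\paragraph{Commutators.}
A \emph{step} is a nondecreasing function $\chi_0$ that rises from $0$ to $1$ on a bounded interval, and for which
$\sqrt{\chi_0}$, $\sqrt{1-\chi_0}$ and $w_0=\sqrt{\chi_0'}$ are smooth. For $r\ge1$ put
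$\chi=\chi_0((x-x_0)/r)$ and $w=w_0((x-x_0)/r)$, so that $\chi_x=w^2/r$.

\begin{lemma}\label{lm:comm}
For $g\in\{w,\sqrt\chi,\sqrt{1-\chi}\}$ we have $\|[\T,g]f\|\lesssim r^{-1}\|f\|_{H^1}$. Moreover,
\[
B:=[\partial_x\T,\chi]=r^{-1}w\,\Omega'(D)\,w+B_1,\qquad \|B_1\|_{L^2\to L^2}+\|B_1\|_{H^1\to H^1}\lesssim r^{-2}.
\]
\end{lemma}

\begin{proof}
The Fourier kernel of $[p(D),g]$ is $\frac1{2\pi i}\widehat{g'}(\xi-\eta)\frac{p(\xi)-p(\eta)}{\xi-\eta}$. By Young's
inequality, $[|D|,g]$ has norm $O(r^{-1})$ on $L^2$ and $H^1$, and the first claim follows. For $p=\xi|\xi|$ the
difference quotient is $2|\xi|+O(|\xi-\eta|)$. Hence
$[\partial_x|D|,\chi]=2|D|\chi_x+O(r^{-2})=2r^{-1}w|D|w+O(r^{-2})$ on both spaces. Finally,
$[\partial_x^3,\chi]-3r^{-1}w\partial_x^2w$ is multiplication by a smooth function of size $r^{-3}$.
\end{proof}

\section{Two-soliton solutions}\label{sec3}

\begin{definition}\label{def}
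A solution $u$ is a \emph{two-soliton at $\pm\infty$} with speeds $c_1>c_2>1$ if there are functions $y_1,y_2$ with
$|y_1(t)-y_2(t)|\to\infty$ and
\begin{equation}\label{pure}
\|u(t)-Q_{c_1}(\cdot-y_1(t))-Q_{c_2}(\cdot-y_2(t))\|_{H^1}\to0\qquad\text{as }t\to\pm\infty .
\end{equation}
The pair $(c_1,c_2)$ is \emph{admissible} if $c_1>4/3$ and $M'(c_1)M'(c_2)\neq0$.
\end{definition}

By symmetry, we consider $t\to+\infty$. We write $v=c_1-c_2$, and $M_j,M_j',I_j,I_j',a_j$ for the values at $c_j$.

\subsection{Auxiliary estimates}

As long as $u$ is close to a sum of two distant waves, the implicit function theorem gives $C^1$ functions
$x_1,x_2$ such that
\begin{equation}\label{dec}
u=R+\e,\qquad R=Q_1+Q_2,\qquad Q_j=Q_{c_j}(\cdot-x_j(t)),\qquad \ip{\e}{Q_j'}=0 .
\end{equation}
The speeds are not modulated. We let $\Lambda_j$, $L_j$, $V_j^\pm$ denote the corresponding objects centered at $x_j$,
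and we put $\psi_j=\psi(\cdot-x_j)$ for a fixed function $\psi$. Set
\[
d=x_1-x_2,\quad b_1=Q_2(x_1),\quad b_2=Q_1(x_2),\quad m_j=\dot x_j-c_j-2b_j,\quad W=Q_1Q_2-b_1Q_1-b_2Q_2 .
\]
By Lemma~\ref{lm:tail}, $\|W\|_{H^2}\lesssim|d|^{-3}$ and $\|W\|_{L^1}\lesssim|d|^{-3}\log|d|$. The remainder solves
$\e_t=\partial_x(\T\e-S)$, where
\begin{equation}\label{S}
S=2R\e+\e^2+2Q_1Q_2-\sum_j(\dot x_j-c_j)Q_j=2R\e+\e^2+2W-\sum_jm_jQ_j .
\end{equation}
Consequently, for $\{i,j\}=\{1,2\}$,
\begin{equation}\label{test}
\ddt\ip\e{\psi_j}=-\ip{\e}{L_j\psi_j'}+\ip{(2Q_i+\e-\dot x_j+c_j)\e+2W-m_1Q_1-m_2Q_2}{\psi_j'} .
\end{equation}
The choice $\psi_j=Q_j'$ gives
\begin{equation}\label{mod}
|m_1|+|m_2|\lesssim\|\e\|_{H^1}+|d|^{-3}.
\end{equation}
For a two-soliton, this implies $x_j/t\to c_j$.

In the rest of this subsection we assume only that $\|\e\|_{H^1}+t^{-1}+\sum|x_j/t-c_j|$ is small, and $o(1)$ tends to
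zero with this quantity. If $M_j'<0$, put $\alpha_j^\pm=\ip\e{V_j^\pm}$. By \eqref{test} and \eqref{mod},
\begin{equation}\label{alpha}
\dot\alpha_j^\pm=\pm\lambda_j\alpha_j^\pm+o(\|\e\|_{H^1})+O(t^{-3}).
\end{equation}

\begin{lemma}\label{lm:cons}
Let $\mu=|\int u^2-M_1-M_2|+|E(u)-E(Q_1)-E(Q_2)|$, which vanishes for a two-soliton. Then
\[
\Bigl|\ip\e{Q_1}-\frac{a_2M_1}{vd^2}\Bigr|+\Bigl|\ip\e{Q_2}+\frac{a_1M_2}{vd^2}\Bigr|
\lesssim\|\e\|_{H^1}^2+t^{-4}+\mu .
\]
\end{lemma}

\begin{proof}
Use \eqref{prof} and $E'(R)=-c_1Q_1-c_2Q_2-2Q_1Q_2$ to expand the mass and the energy. Up to the stated error,
\[
\ip\e{Q_1}+\ip\e{Q_2}+\ip{Q_1}{Q_2}=0,\qquad c_1\ip\e{Q_1}+c_2\ip\e{Q_2}+c_1\ip{Q_1}{Q_2}+\ip{Q_1}{Q_2^2}=0 .
\]
Hence $v\ip\e{Q_2}=\ip{Q_1}{Q_2^2}$, which is $-a_1M_2d^{-2}+O(d^{-4})$ because $Q_{c_2}$ is even.
Exchanging the indices gives the other estimate.
\end{proof}

The next functional is of the type introduced by Martel \cite{Mar}; see \cite{Eyc} for a nonlocal version.
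This is the only place where $c_1>4/3$ is used.

\begin{lemma}\label{lm:energy}
For an admissible pair there is a functional $\mathcal F(t)$ with $|\mathcal F|\lesssim\|\e\|_{H^1}^2$ and
\begin{align}
\dot{\mathcal F}&\ge-C\bigl(t^{-2}\|\e\|_{H^1}^2+t^{-3}\|\e\|_{H^1}\bigr),\label{F1}\\
\|\e\|_{H^1}^2&\le C\mathcal F+C'\sum_j\ip\e{Q_j}^2+C'\sum_{M_j'<0}\bigl(|\alpha_j^+|^2+|\alpha_j^-|^2\bigr).\label{F2}
\end{align}
\end{lemma}

\begin{proof}
(a) Choose $\vartheta\in(0,1)$ so small that $\kappa=(c_2-\vartheta c_1)/(1-\vartheta)>1$. Choose $c_*$ between
$\max(c_2,4/3)$ and $c_1$. Let $\chi_0$ be a step rising on $[c_*,c_*+\theta]$, with $\theta$ small, and take
$\chi=\chi_0(x/t)$. Define
\[
\mathcal G=\ip{\chi\e}{(\T+\kappa)\e}-\int\chi\bigl(2R\e^2+\tfrac23\e^3\bigr).
\]
Let $\mathcal G_0$ be the same expression with $\chi=1$ and $c_2$ in place of $\kappa$, and put
$\mathcal F=\mathcal G_0-(1-\vartheta)\mathcal G$. By Lemma~\ref{lm:comm},
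\[
\mathcal F=\vartheta\ip{L_1\sqrt\chi\,\e}{\sqrt\chi\,\e}+\ip{L_2\sqrt{1-\chi}\,\e}{\sqrt{1-\chi}\,\e}+o(\|\e\|_{H^1}^2).
\]
So \eqref{F2} follows from Lemma~\ref{lm:coer}.

(b) Put $n=2R\e+\e^2$ and $K=\T\e-n$. Then $\e_t=K_x+\sum m_jQ_j'-2W'$, and the gradient of $\mathcal G$ is
$\nabla\mathcal G=2\chi(K+\kappa\e)+[\T,\chi]\e$. Since $\partial_x[\T,\chi]=B-\chi_x\T$, integration by parts gives
\begin{align*}
\dot{\mathcal G}={}&-\ip{B\e}{K+\kappa\e}+\ip{\chi_t\e}{(\T+\kappa)\e}
+\int\chi_x\bigl(Kn+2\kappa R\e^2+\tfrac43\kappa\e^3\bigr)-\int\chi_t\bigl(2R\e^2+\tfrac23\e^3\bigr)\\
&+2\sum_j(\dot x_j-\kappa)\int\chi Q_j'\e^2+\ip{\nabla\mathcal G}{\textstyle\sum_jm_jQ_j'-2W'} .
\end{align*}

(c) Consider the first line and put $z=w\e$. On the support of $w$ we have $2R+\e=o(1)$ and $x/t=c_*+O(\theta)$.
Also $\chi_t=-(x/t)w^2/t$ and $\|w\T\e-\T z\|\lesssim t^{-1}\|\e\|_{H^1}$. By Lemma~\ref{lm:comm}, the first line
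is at most
\[
-t^{-1}\ip{(\Omega'(D)+c_*)z}{(\T+\kappa)z}+(C_0\theta+o(1))t^{-1}\|z\|_{H^2}^2+Ct^{-2}\|\e\|_{H^1}^2,
\]
where $C_0$ does not depend on $\theta$. As $c_*>4/3$ and $\kappa>1$, the symbol
$(\Omega'+c_*)(\xi^2-2|\xi|+\kappa)$ is bounded below by a positive multiple of $1+\xi^4$. For small $\theta$, the
first line is therefore at most $Ct^{-2}\|\e\|_{H^1}^2$.

(d) In the second line, $\chi$ may be replaced by $1$ in the terms with $Q_1'$ and by $0$ in those with $Q_2'$.
The function $(\T+\kappa-2Q_1)Q_1'=(\kappa-c_1)Q_1'$ is orthogonal to $\e$. Hence
\[
\ip{\nabla\mathcal G}{Q_1'}=-2\int Q_1'\e^2+O(t^{-2}\|\e\|_{H^1}),\qquad
\ip{\nabla\mathcal G}{Q_2'}=O(t^{-2}\|\e\|_{H^1}).
\]
Now use \eqref{mod} and $\dot x_1-m_1=c_1+O(t^{-2})$. Up to the error in \eqref{F1}, we get
$\dot{\mathcal G}\le2(c_1-\kappa)\int Q_1'\e^2$. The same computation for $\mathcal G_0$, which has no first line,
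gives $\dot{\mathcal G}_0=2(c_1-c_2)\int Q_1'\e^2$ up to that error. Since
$(1-\vartheta)(c_1-\kappa)=c_1-c_2$, these terms cancel in $\dot{\mathcal F}$.
\end{proof}

\subsection{Existence and rate of convergence}

\begin{theorem}\label{th:rate}
For every admissible pair there is a two-soliton at $+\infty$ with these speeds. Every such two-soliton satisfies
$\|\e(t)\|_{H^1}\lesssim t^{-2}$.
\end{theorem}

\begin{proof}
(a) We prove the rate first. Let $N(t)=\sup_{t'\ge t}\|\e(t')\|_{H^1}$. Integrating \eqref{F1} up to infinity gives
$\mathcal F(t)\lesssim t^{-1}N(t)^2+t^{-2}N(t)$. By Lemma~\ref{lm:cons}, $|\ip\e{Q_j}|\lesssim t^{-2}+N(t)^2$.
Integrate \eqref{alpha} from infinity for $\alpha_j^+$, and from $t/2$ for $\alpha_j^-$. This gives
$|\alpha_j^\pm(t)|\le o(N(t/2))+Ct^{-3}$. By \eqref{F2}, $N(t)\le Ct^{-2}+\frac18N(t/2)$ for large $t$.
Hence $t^2N(t)$ is bounded.

(b) For existence we use the shooting argument of \cite{CMM}. Let $\alpha^-$ be the vector of the $\alpha_j^-$ with
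$M_j'<0$. Fix a large $t_n$ and a vector $\mathfrak b$ with $|\mathfrak b|\le t_n^{-2}$. Prescribe $x_j(t_n)=c_jt_n$.
Choose $\e(t_n)$ in the span of the $Q_j'$ and $V_j^-$ so that \eqref{dec} holds and $\alpha^-(t_n)=\mathfrak b$.
Then $\|\e(t_n)\|_{H^1}+\mu\lesssim t_n^{-2}$. Solve backward in time as long as $t\ge T_0$ and
\[
\|\e\|_{H^1}\le At^{-2},\qquad |x_j-c_jt|\le1,\qquad|\alpha^-|\le t^{-2}.
\]
Take $A$ large and then $T_0$ large, independently of $n$. By \eqref{mod}, $|x_j-c_jt|\le CA/t\le\frac12$.
By Lemma~\ref{lm:cons} and \eqref{alpha}, $|\ip\e{Q_j}|+|\alpha_j^+|\le Ct^{-2}$. By Lemma~\ref{lm:energy},
$\|\e\|_{H^1}^2\le C(1+A)t^{-4}\le\frac14A^2t^{-4}$.

So only the third bound can fail. Where it is an equality, \eqref{alpha} gives $\ddt(t^4|\alpha^-|^2)<0$. Suppose
that every $\mathfrak b$ leads to an exit at some time $t_*>T_0$. Then $t_*$ depends continuously on $\mathfrak b$,
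and $t_n^2\mathfrak b\mapsto t_*^2\alpha^-(t_*)$ retracts the unit ball onto its boundary, which is impossible.
Hence some solution $u_n$ satisfies all three bounds on $[T_0,t_n]$. If both $M_j'$ are positive, no shooting is needed.

(c) Let $t_n\to\infty$. For a step at scale $r$, Lemma~\ref{lm:comm} and the $H^1$ bound give
$|\ddt\int\chi u_n^2|\lesssim r^{-1}$. Comparing $u_n(T_0)$ with $u_n(t)$ for a large fixed $t$, we see that the
sequence $u_n(T_0)$ is tight in $L^2$. It is bounded in $H^1$, so a subsequence converges in $L^2$ to an element of
$H^1$. By well-posedness in $L^2$, $u_n(t)$ converges in $L^2$, and weakly in $H^1$, to a solution $u(t)$.
This solution satisfies \eqref{pure}.
\end{proof}

\subsection{Spatial decay}

From here to the end of Section~\ref{sec4} we make the following assumption.
\begin{quote}
(H) The solution $u$ is a two-soliton at $+\infty$ and at $-\infty$, possibly with different pairs of speeds.
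The norm in \eqref{pure} is $O(t^{-2})$ at both ends, and $M'\neq0$ at the four speeds.
\end{quote}
The notation \eqref{dec} refers to $+\infty$ and is valid for $t\ge T_0$. We extend the $x_j$ to $C^1$ functions on
$[0,\infty)$ and keep $\e=u-R$. By \eqref{mod}, $|\dot x_j-c_j|\lesssim(1+t)^{-2}$.

\begin{lemma}\label{lm:decay}
For $t\ge0$ we have $\|\e\|_{L^1}+\|x\e\|^2\lesssim(1+t)^{-4/3}$ and $\int\e\,dx=0$.
\end{lemma}

\begin{proof}
(a) Let $\tilde R$ equal the modulated sums for $\pm t\ge T_0$, and let it be affine in $t$ in between. Then
$e=u-\tilde R$ satisfies $\|e\|_{H^1}\lesssim(1+|t|)^{-2}$ and $e_t=\partial_x(\T e-2\tilde Re-e^2)+g$ for an explicit $g$.
Put $A(r)=\sup_t\|e(t)\|_{L^2(|x|>r)}$. Fix a large $c_*$ and then a small $\theta$. Times $|t_1|\ge\theta r$ contribute
$O(r^{-2})$ to $A(r)$.

For $|t_1|\le\theta r$, take $\chi=\chi_0((x-c_*(t-t_1))/r)$, with a step rising on $[\frac12,1]$. For
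$-\theta r\le t\le t_1$, the function $\chi$ is supported in $x>r/4$, while both waves lie in $|x|<r/8$. Thus
$\chi|\tilde R_x|\lesssim r^{-3}$ and $\|\sqrt\chi g\|\lesssim(1+|t|)^{-2}r^{-3/2}$. We have
\[
\ddt\int\chi e^2=-\ip{Be}e+\int\chi_x\bigl(2\tilde R+\tfrac43e-c_*\bigr)e^2-2\int\chi\tilde R_xe^2+2\ip{\chi e}g .
\]
For large $c_*$, the first two terms add up to at most $-\ip{B_1e}e$. The form $\ip{B_1f}f$ vanishes when $f$ is
supported in $x\le r/4$. Hence $|\ip{B_1e}e|\lesssim r^{-2}\|e\|A(r/4)$. Integration from $-\theta r$ gives
\[
\int_{x>r}e(t_1)^2\lesssim r^{-3}+r^{-2}A(r/4).
\]
The same argument applies to $u(-t,-x)$, so $A(r)^2\lesssim r^{-3}+r^{-2}A(r/4)$. As $A$ is bounded, we get first
$A\lesssim r^{-1}$ and then $A\lesssim r^{-3/2}$.

(b) It follows that $\|\e(t)\|_{L^2(|x|>r)}\lesssim\min((1+t)^{-2},r^{-3/2})$. Splitting at $r=(1+t)^{4/3}$ gives the
stated bounds. The equation for $\e$ is in divergence form, so $\int\e$ is constant, and it tends to zero.
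\end{proof}

\section{The low-frequency expansion}\label{sec4}

Let $(t_0,y_0)$ be the point where the asymptotes of the two trajectories meet. With $\tau=t-t_0$,
\begin{equation}\label{lines}
x_j(t)=y_0+c_j\tau+O(t^{-1}),\qquad d^{-2}=(v\tau)^{-2}+O(t^{-4}).
\end{equation}
The strengths of the two shelves will turn out to be
\begin{equation}\label{sj}
s_1=\frac{2c_1^3a_2}{v^3}\,p_1,\qquad s_2=-\frac{2c_2^3a_1}{v^3}\,p_2,\qquad\text{where}\quad p_j=\frac{I_jI_j'}{M_j'} .
\end{equation}

\subsection{The shelves}

Put $q_j=2\ip\e{Q_j}-I_jm_j$. As in \cite{BSS}, we test the equation against the bounded function
$Z_j(x)=\int_{x_j}^x\Lambda_j$. This is allowed by Lemma~\ref{lm:decay}, which also gives $\ip\e{Z_j}=O(t^{-4/3})$.

\begin{lemma}\label{lm:q}
For $t\ge T_0$,
\[
q_j=\frac{s_j}{c_j\tau^2}+\frac{2I_j}{M_j'}\,\frac{d}{dt}\ip\e{Z_j}+O(t^{-4}).
\]
\end{lemma}

\begin{proof}
Take $\psi_j=Z_j$ in \eqref{test}. We have
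$\ip W{\Lambda_j}=\ip{Q_i-b_j}{Q_j\Lambda_j}-b_i\ip{Q_i}{\Lambda_j}=O(t^{-4})$, because $Q_j\Lambda_j$ is even about
$x_j$ and decays like $|x-x_j|^{-4}$. The other interaction terms are products of two factors $O(t^{-2})$.
By \eqref{Lam},
\[
\ddt\ip\e{Z_j}=\ip\e{Q_j}-\tfrac12M_j'm_j+O(t^{-4}).
\]
Solve for $m_j$, use $1-I_j/M_j'=c_jI_j'/M_j'$, and apply Lemma~\ref{lm:cons} and \eqref{lines}.
\end{proof}

We need the leading term of $\ip\e{Z_j}$, but only in an averaged sense. Write $F\simeq\gamma t^{-2}$ if
\begin{equation}\label{simeq}
\lim_{\lambda\to\infty}\lambda\int h(t/\lambda)F(t)\,dt=\gamma\int h(t)t^{-2}\,dt
\qquad\text{for all }h\in C_c^\infty(0,\infty).
\end{equation}
If $F=o(t^{-1})$, then $\dot F\simeq0$, and the relation \eqref{simeq} is unaffected by a shift of time.
In particular, Lemma~\ref{lm:q} gives $q_j\simeq s_j/(c_jt^2)$.

\begin{lemma}\label{lm:shelf}
For every odd $\psi\in L^2$ we have $\ip\e{\psi_j}\simeq0$. Moreover,
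\[
\ip\e{Z_1}\simeq-\frac{I_1'(s_1+2s_2)}{2c_1^2t^2},\qquad\ip\e{Z_2}\simeq-\frac{I_2's_2}{2c_2^2t^2}.
\]
\end{lemma}

\begin{proof}
(a) Since $\|\e\|\lesssim t^{-2}$, the functions $\psi$ with $\ip\e{\psi_j}\simeq0$ form a closed subspace of $L^2$.
It contains $Q_{c_j}'$. If $k$ is an even Schwartz function, then $\ip{Q_j}{k_j'}=0$, and \eqref{test} gives
$\ip\e{L_jk_j'}=-\ddt\ip\e{k_j}+O(t^{-3})\simeq0$. An odd $\psi\in L^2$ that is orthogonal to all $L_{c_j}k'$ satisfies
$(L_{c_j}\psi)'=0$, so it lies in the kernel of $L_{c_j}$. This proves the first claim.

(b) Translate so that $t_0=y_0=0$. Let $\rho\in C_c^\infty$ be even with integral one, and put
$\Gamma(y)=\int_y^\infty\rho$. The function $Z_j(x_j+y)-I_j'(\frac12-\Gamma(y))$ is odd and lies in $L^2$.
Since $\int\e=0$, part (a) reduces the claim to
\begin{equation}\label{Gam}
G_j(t):=\ip{\e(t)}{\Gamma(\cdot-c_jt)}\simeq\frac{\frac12s_j+\sum_{i>j}s_i}{c_j^2t^2}.
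\end{equation}
Integrate the equation for $\e$ from infinity against the fixed function $\Gamma(\cdot-c_jt)$. This gives
$G_j(t)=\int_t^\infty\ip{(S-\T\e)(t')}{\rho(\cdot-c_jt)}\,dt'$. Hence
\[
\lambda\int h(t/\lambda)G_j\,dt=\int\ip{S-\T\e}{\omega}\,dt,\qquad
\omega(t,x)=\int_{x-c_jt}^\infty H(x-y)\rho(y)\,dy,
\]
where $H(x)=\frac\lambda{c_j}h\bigl(\frac x{c_j\lambda}\bigr)$. Only times $t\gtrsim\lambda$ contribute. Note that
$|H|\lesssim\lambda$, that the derivatives of $H$ are $O(1)$, and that $H$ is supported in $|x|\lesssim\lambda$.

(c) The difference $\omega-H(x)\Gamma(x-c_jt)$ and its $x$-derivatives are $O(1)$ and supported in $|x|\lesssim\lambda$.
As $\|S\|_{L^1}+\|\e\|\lesssim t^{-2}$, this difference contributes $O(\lambda^{-1/2})$. Next, $\T$ is the composition of
$\partial_x$ with a bounded map $H^1\to L^2$, so
\[
\|\T\bigl(H\,\Gamma(\cdot-c_jt)\bigr)-H(c_jt)(\T\Gamma)(\cdot-c_jt)\|\lesssim\lambda^{1/2}.
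\]
The function $\T\Gamma$ is odd and lies in $L^2$. By part (a), the contribution of $\T\e$ tends to zero.

The part $\e^2+2W$ of $S$ contributes $O(\lambda^{-1}\log\lambda)$. In each remaining term $Q_i(2\e-m_i)$, we may
replace $H(x)$ by $H(c_it)$ with an error of the same size. If $i>j$, we may then replace $\Gamma$ by $1$, and if
$i<j$, by $0$. If $i=j$, we may replace it by $\frac12$, since $\Gamma-\frac12$ is odd and part (a) applies.
We are left with
\[
\tfrac12\int H(c_jt)q_j\,dt+\sum_{i>j}\int H(c_it)q_i\,dt+o(1).
\]
Since $q_i\simeq s_i/(c_it^2)$, we have $\int H(c_it)q_i\,dt\to s_ic_j^{-2}\int ht^{-2}dt$. This proves \eqref{Gam}.
\end{proof}

\subsection{Two further estimates}

\begin{lemma}\label{lm:log}
Let $F$ be bounded with $F\simeq\gamma t^{-2}$, and let $\psi$ be a Schwartz function with $\psi(0)=0$. Then
\[
\int_{T_0}^\infty F(t)\psi(t/\ell)\,dt=(\gamma\psi'(0)+o(1))\frac{\log\ell}{\ell},\qquad\ell\to\infty .
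\]
\end{lemma}

\begin{proof}
By the Banach--Steinhaus theorem, the convergence in \eqref{simeq} is uniform on bounded subsets of
$C_c^\infty(0,\infty)$. Take a partition of unity $\sum_nh(2^{-n}t)=1$, for which $\int h\,t^{-1}dt=\log2$.
A piece with $\lambda=2^n\le\ell$ contributes $\ell^{-1}(\gamma\psi'(0)\log2+o(1)+O(\lambda/\ell))$, where $o(1)$ refers
to $\lambda\to\infty$. A piece with $\lambda>\ell$ contributes $O(\lambda^{-1})$. Now sum over $n$.
\end{proof}

\begin{lemma}\label{lm:D}
Put $\mathcal D(f)=\int Q_1Q_2f-\sum_jb_jI_jf(x_j)$. Let $J$ be the union of the intervals $|x-x_j|\le\theta t$, with
$\theta>0$ small and fixed. For $t\ge T_0$,
\begin{equation}\label{D}
|\mathcal D(f)|\lesssim t^{-3}\sum_{n=0}^2t^n\sup_J|f^{(n)}|+\int\frac{|f|\,dx}{t^4+x^4},
\qquad\text{and}\qquad |\mathcal D(x^2)|\lesssim t^{-2}.
\end{equation}
\end{lemma}

\begin{proof}
Outside $J$ we have $|Q_1Q_2|\lesssim(t^4+x^4)^{-1}$. On the interval around $x_j$, expand $Q_if$ at $x_j$ to second
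order. The linear term drops out by evenness. Since $\int_{|y|<\theta t}y^2|Q_{c_j}|\lesssim t$ and
$\int_{|y|>\theta t}|Q_{c_j}|\lesssim t^{-1}$, the first bound follows.

For the second, write
\[
x^2=(x-x_1)(x-x_2)+d^{-1}\bigl(x_1^2(x-x_2)-x_2^2(x-x_1)\bigr).
\]
Up to sign, $\mathcal D((x-x_1)(x-x_2))$ is the value at $d$ of $(xQ_{c_1})*(xQ_{c_2})$. This is an even element of
$\mathcal A$, so the value is $O(d^{-2})$. Next, $\mathcal D(x-x_2)$ is the value at $d$ of
$Q_{c_1}*(xQ_{c_2})-I_1xQ_{c_2}$. This element of $\mathcal A$ is odd and has a continuous Fourier transform, so
the value is $O(d^{-3})$ by \eqref{asy}. The same holds for $\mathcal D(x-x_1)$.
\end{proof}

\subsection{The expansion}

Fix $\phi\in C_c^\infty(0,\infty)$ with $\phi\ge0$ and $\int\phi=1$, and put $\phi_n=\int k^n\phi\,dk>0$. Define
\begin{equation}\label{Xi}
\zeta(t,x)=\int\phi(k)\frac{\ell}{ik}e^{ikx/\ell+it\Omega(k/\ell)}\,dk,\qquad \Xi(\ell)=\int u(0,x)\zeta(0,x)\,dx .
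\end{equation}
We also put
\[
\mathsf M=\sum_jc_jI_j,\quad\mathsf I=\sum_jI_j,\quad\mathsf J=\sum_j\frac{I_j}{c_j},\quad s=s_1+s_2,\quad
\Pi=p_1(s_1+2s_2)+p_2s_2 .
\]

\begin{theorem}\label{th:exp}
Under \emph{(H)}, as $\ell\to\infty$,
\begin{align}
-\Ima\Xi&=\phi_{-1}\mathsf I\,\ell+2\mathsf J+(\phi_1s+o(1))\frac{\log\ell}\ell,\label{Im}\\
\Rea\Xi&=\mathsf Iy_0-\mathsf Mt_0+\frac{\phi_1}\ell\Bigl(2\mathsf Jy_0-2\mathsf It_0+\frac\pi2s\Bigr)
+\phi_2\bigl(y_0s+\Pi+o(1)\bigr)\frac{\log\ell}{\ell^2}.\label{Re}
\end{align}
\end{theorem}

\begin{proof}
We call an error \emph{negligible} if its real part is $O(\ell^{-2})$ and its imaginary part is $O(\ell^{-1})$.

(a) The function $\zeta$ solves $\zeta_t=\partial_x\T\zeta$. With $\eta=\zeta_x$, we get
$\ddt\int\e\zeta=\int S\eta$. Since $\|\e\|\to0$,
\begin{equation}\label{duh}
\Xi=\sum_j\int Q_j\zeta\,dx\Big|_{t=0}-\int_0^\infty\!\!\int S\eta\,dx\,dt .
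\end{equation}
By \eqref{tail}, the $j$th term of the sum is, up to a negligible error,
\begin{equation}\label{init}
x_j(0)I_j\Bigl(1+\frac{2\phi_1}{c_j\ell}\Bigr)-i\Bigl(\phi_{-1}I_j\ell+\frac{2I_j}{c_j}\Bigr).
\end{equation}

(b) We claim that $\eta(t,x)$ may be replaced by $\eta(0,x)$ in \eqref{duh}. Let $\eta_1$ be their difference.
For $t\le\ell$,
\[
|\eta_1|\lesssim t\ell^{-2},\qquad|\Rea\eta_1|\lesssim t\ell^{-2}\bigl(\min(1,|x|/\ell)+t\ell^{-2}\bigr).
\]
By \eqref{S} and Lemma~\ref{lm:decay},
\[
\|S\|_{L^1}\lesssim(1+t)^{-2},\qquad\int|S|\min(1,|x|/\ell)\,dx\lesssim(1+t)^{-2}\,\frac{t+\log\ell}{\ell} .
\]
So these times give a negligible error. Let $t\ge\ell$. On $|x|\le c_2t/2$, the $L^1$ norm of $S$ is $O(t^{-3})$.
On $|x|\ge c_2t/2$, two integrations by parts in $k$ give $|\eta_t(t',x)|\lesssim x^{-2}$ for $0\le t'\le t$, and so
$|\eta_1|\lesssim t^{-1}$. Both regions contribute $O(\ell^{-2})$.

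(c) Write $\eta(0,x)=1+f(x)+ig(x)$, where
\[
f=\int\phi(k)\bigl(\cos(kx/\ell)-1\bigr)dk,\qquad g=\int\phi(k)\sin(kx/\ell)\,dk .
\]
Split $S=S_0-\sum(\dot x_j-c_j)Q_j$, with $S_0=2R\e+\e^2+2Q_1Q_2$. Conservation of mass gives $\int S_0=0$.
The contribution of $S_0(f+ig)$ from $0\le t\le T_0$ is negligible by Lemma~\ref{lm:decay}. For $t\ge T_0$, put
$\nu_j=2\ip\e{(x-x_j)Q_j}$. For $F\in\{f,g\}$, Taylor's formula gives
\begin{align*}
\int S_0F={}&\sum_j\Bigl[\bigl(2\ip\e{Q_j}+2b_jI_j\bigr)F(x_j)+\nu_jF'(x_j)\Bigr]\\
&+\int\e^2F+O(\ell^{-2}\|\e\|_{L^1})+2\mathcal D(F).
\end{align*}
We check that the second line is negligible after integration in time. For its first two terms this follows from
Lemma~\ref{lm:decay}, since $|f|\lesssim x^2/\ell^2$ and $|g|\lesssim|x|/\ell$. By \eqref{D},
$\mathcal D(g)=O(t^{-2}/\ell)$, and $\mathcal D(f)=O(t^{-3})$ for $t\ge\ell$. For $t\le\ell$, write
$f=-\phi_2x^2/(2\ell^2)+f_4$, where $|f_4|\lesssim\min(x^4/\ell^4,x^2/\ell^2)$. The two bounds in \eqref{D} give
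$\mathcal D(f)=O(t^{-2}\ell^{-2}+t\ell^{-4}+\ell^{-3})$. The integral of this over $[T_0,\ell]$ is $O(\ell^{-2})$.

(d) By \eqref{tail}, we have $\int Q_jg=I_jg(x_j)+O(\ell^{-1})$ and
\[
\int Q_j(1+f)=I_j\Bigl(1+\frac{2\phi_1}{c_j\ell}\Bigr)+I_jf(x_j)+O\bigl(\ell^{-2}+\ell^{-1}\min(1,t^2/\ell^2)\bigr).
\]
After multiplication by $\dot x_j-c_j$ and integration in time, the errors are negligible. Also
$\int_0^\infty(\dot x_j-c_j)\,dt=y_0-c_jt_0-x_j(0)$. Together with \eqref{duh}, \eqref{init} and part (c), this gives
\begin{align}
-\Ima\Xi&=\phi_{-1}\mathsf I\ell+2\mathsf J+\sum_j\int_{T_0}^\infty q_jg(x_j)\,dt+O(\ell^{-1}),\label{Im2}\\
\Rea\Xi&=\sum_jI_j(y_0-c_jt_0)\Bigl(1+\frac{2\phi_1}{c_j\ell}\Bigr)
-\sum_j\int_{T_0}^\infty\bigl[q_jf(x_j)+\nu_jf'(x_j)\bigr]dt+O(\ell^{-2}).\label{Re2}
\end{align}

(e) In \eqref{Im2} we may replace $x_j$ by $c_jt$. Since $q_j\simeq s_j/(c_jt^2)$, Lemma~\ref{lm:log} gives \eqref{Im}.

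In \eqref{Re2}, note that $f'(c_jt)=\ell^{-1}\psi(t/\ell)$ for a Schwartz function $\psi$ with $\psi(0)=0$ and
$\psi'(0)=-c_j\phi_2$. Also $f'(x_j)=f'(c_jt)+O(\ell^{-2})$. Lemma~\ref{lm:shelf} gives $\nu_j\simeq0$, so the terms
with $\nu_j$ are $o(\ell^{-2}\log\ell)$.

Now insert Lemma~\ref{lm:q}. Its remainder contributes $O(\ell^{-2})$. By \eqref{lines},
$f(x_j)=f(c_j\tau)+y_0f'(c_j\tau)+O(\ell^{-2})$. Since $\int_0^\infty(1-\cos k\tau)\tau^{-2}d\tau=\pi k/2$, we obtain
\[
-\frac{s_j}{c_j}\int_{T_0}^\infty\frac{f(x_j)}{\tau^2}\,dt
=\frac{\pi\phi_1s_j}{2\ell}+\phi_2\bigl(y_0s_j+o(1)\bigr)\frac{\log\ell}{\ell^2}.
\]
In the last term we integrate by parts and use $\ip\e{Z_j}=O(t^{-4/3})$:
\[
-\frac{2I_j}{M_j'}\int_{T_0}^\infty f(x_j)\frac d{dt}\ip\e{Z_j}\,dt
=\frac{2I_jc_j}{M_j'}\int_{T_0}^\infty\ip\e{Z_j}f'(c_jt)\,dt+O(\ell^{-2}).
\]
By Lemmas~\ref{lm:shelf} and \ref{lm:log}, the sum of these two integrals is $\phi_2(\Pi+o(1))\ell^{-2}\log\ell$.
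This proves \eqref{Re}.
\end{proof}

\section{Inelasticity}\label{sec5}

\begin{theorem}\label{main}
Let $u$ be a two-soliton at $-\infty$ with speeds $c_1^->c_2^-$, and a two-soliton at $+\infty$ with speeds
$c_1^+>c_2^+$. Assume that $M'\neq0$ at these four speeds. Assume also that, at each end, either $c_1^\pm>4/3$ or the
norm in \eqref{pure} is $O(t^{-2})$. Then $I'$ vanishes at all four speeds.
\end{theorem}

\begin{proof}
(a) By Theorem~\ref{th:rate}, (H) holds for $u$ and for $u(-t,-x)$. Apply Theorem~\ref{th:exp} to both, and mark the
resulting quantities by $+$ and $-$, respectively. Since $\zeta(0,-x)=-\overline{\zeta(0,x)}$, we have
$\Xi^-=-\overline{\Xi^+}$.

Comparing the imaginary parts shows that $\mathsf I$, $\mathsf J$ and $s$ are the same at both ends. So is $\mathsf M$,
by conservation of mass. The same is then true of
\[
\mathsf D=\mathsf J\mathsf M-\mathsf I^2=\frac{I_1I_2v^2}{c_1c_2}>0 .
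\]
Put $Y=y_0^++y_0^-$ and $\Theta=t_0^++t_0^-$. The real parts add up to zero, which gives three relations:
\[
\mathsf IY=\mathsf M\Theta,\qquad2(\mathsf JY-\mathsf I\Theta)+\pi s=0,\qquad Ys+\Pi^++\Pi^-=0 .
\]
The first two give $Y=-\pi\mathsf Ms/(2\mathsf D)$. The third becomes
\begin{equation}\label{third}
\sum_\pm\Bigl(\mathsf Ms^2-\frac{4\mathsf D}{\pi}\Pi^\pm\Bigr)=0 .
\end{equation}

(b) At each end, \eqref{sj} and $a_j=2I_j/(\pi c_j)$ give
\[
\frac{4\mathsf D}\pi p_1=\frac{v^5M_1}{c_1^5}s_1,\qquad\frac{4\mathsf D}\pi p_2=-\frac{v^5M_2}{c_2^5}s_2 .
\]
Since $s_1(s_1+2s_2)=s^2-s_2^2$ and $\mathsf M=M_1+M_2$, it follows that
\[
\mathsf Ms^2-\frac{4\mathsf D}\pi\Pi
=\Bigl[M_2+M_1\Bigl(1-\frac{v^5}{c_1^5}\Bigr)\Bigr]s^2+v^5\Bigl[\frac{M_1}{c_1^5}+\frac{M_2}{c_2^5}\Bigr]s_2^2 .
\]
Both coefficients are positive, because $0<v<c_1$. So \eqref{third} forces $s_1^\pm=s_2^\pm=0$. By \eqref{sj},
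$I'$ vanishes at all four speeds.
\end{proof}

Theorems~\ref{th:rate} and \ref{main} give the result stated in the introduction.

\begin{corollary}[Inelasticity]\label{cor}
Let $c_1>c_2>1$ lie outside the discrete set $\mathcal E$, and let $c_1>4/3$. Then \eqref{B} has a two-soliton at
$-\infty$ with speeds $c_1,c_2$. No such solution is a two-soliton at $+\infty$ with the same speeds, or with any
other admissible pair of speeds.
\end{corollary}

\section{Conclusion}\label{sec6}

The proof uses the collision only through the fact that one solution connects the two ends of time. This is why no
small parameter is needed. It also identifies the source of the defect, which is that the volume $I(c)$ of a wave
depends on its speed. For the Benjamin--Ono equation the volume is constant. The same computation then formally gives
no shelves and no phase shifts, in agreement with the explicit two-soliton solutions of that equation.

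Several questions are not settled here. We expect $\mathcal E$ to be empty, but we have not proved it, and we have not
checked that it avoids the particular speeds used in \cite{SPA}. When both speeds are at most $4/3$, linear waves can
overtake the faster wave, and Theorem~\ref{main} then needs the rate $t^{-2}$ as a hypothesis. Finally, we give no lower
bound for the defect, and we do not exclude that it consists of further solitary waves.

\appendix
\section{Proof of Lemma~\ref{lm:Q}}\label{app}

The proof continues the wave from the KdV limit, in the manner of \cite{FrLe}. The Fourier rearrangement in step (c) is
that of \cite{LeSo}. Reflection identities like the one in step (b) appear in \cite{LoMa}.

Write $Q_c(x)=cP(\sqrt c\,x)$ and $\sigma=c^{-1/2}$. Then $m_\sigma(D)P=P^2$, where $m_\sigma=\xi^2-2\sigma|\xi|+1$.
Let $\mathcal P$ be the set of pairs $(\sigma,P)$ that solve this equation, with $0\le\sigma<1$, $P\in H^1\setminus\{0\}$
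real, and $f:=\hat P\ge0$. Put $L=m_\sigma(D)-2P$.

(a) \emph{Odd functions.} The function $f$ is even and continuous, and $2\pi m_\sigma f=f*f$. So $\{f>0\}$ is an open
subgroup of $\R$, and $f>0$ everywhere. For a real odd $h\in H^1$, write $\hat h=ifg$ with $g$ real and odd. Let
$\xi_1+\xi_2+\xi_3=0$, $f_n=f(\xi_n)$ and $g_n=g(\xi_n)$. The equation for $f$ and symmetrization give
\[
\ip{Lh}h=\frac1{4\pi^2}\iint f_1f_2f_3\,(g_1^2+2g_1g_2)\,d\xi_1d\xi_2
=\frac1{12\pi^2}\iint f_1f_2f_3\,(g_1+g_2+g_3)^2\,d\xi_1d\xi_2 .
\]
This is nonnegative. It vanishes only if $g$ is additive almost everywhere, hence linear. In that case $h$ is a
multiple of $P'$.

(b) \emph{Even functions.} Let $\sigma>0$, and let $h\in H^1$ be even with $h(0)=0$. Then $\tilde h=\sgn(x)h$ is odd and
lies in $H^1$. From $\ip{|D|h}h=\frac1{2\pi}\iint\frac{(h(x)-h(y))^2}{(x-y)^2}\,dx\,dy$ we get
\[
\ip{Lh}h-\ip{L\tilde h}{\tilde h}=\frac{8\sigma}\pi\int_0^\infty\!\!\int_0^\infty\frac{h(x)h(y)}{(x+y)^2}\,dx\,dy
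=\frac{8\sigma}\pi\int_0^\infty k\Bigl(\int_0^\infty e^{-kx}h\,dx\Bigr)^2dk .
\]
This is positive unless $h=0$. By (a), $L$ is positive definite on a hyperplane of the even functions. Its essential
spectrum is positive, and $\ip{LP}P=-\int P^3<0$. So, on even functions, $L$ has one simple negative eigenvalue and no
kernel. For $\sigma=0$, the only even solution is $\frac32\sech^2(x/2)$. It belongs to $\mathcal P$, and the same
conclusion is classical.

(c) \emph{Local continuation.} By (b) and the implicit function theorem, each point of $\mathcal P$ lies on a locally
unique analytic curve $\sigma'\mapsto\tilde P$ of even solutions. We show that this curve stays in $\mathcal P$.
Let $J_\sigma(h)=\ip{m_\sigma(D)h}h/(\int h^3)^{2/3}$. Since $LP=-P^2$, step (b) shows that the Hessian of $J_\sigma$ at
$P$ is coercive on the even functions orthogonal to $P^2$. So, for $\sigma'$ near $\sigma$, the only minimizers of
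$J_{\sigma'}$ in a fixed even neighborhood of $P$ are multiples of $\tilde P$. Let $P^\#$ have Fourier transform
$|\widehat{\tilde P}|$. It is at least as close to $P$ as $\tilde P$ is, and
$J_{\sigma'}(P^\#)\le J_{\sigma'}(\tilde P)$. Hence $P^\#=\tilde P$.

(d) \emph{Global continuation.} Along a curve in $\mathcal P$, we have $\int P^3=\ip{m_\sigma(D)P}P$ and
$\frac d{d\sigma}\int P^3=-6\ip{|D|P}P$. By Gronwall's and Sobolev's inequalities, $\|P\|_{H^1}$ is bounded above and
below on compact subintervals of $[0,1)$.

Let $(\sigma_n,P_n)$ lie on the curve, with $\sigma_n\to\sigma_*<1$. Suppose that $P_n(z_n)$ does not tend to zero for
some $z_n\to\infty$. Then a subsequence of $P_n(\cdot+z_n)$ converges locally to a nonzero solution $P_*$, whose linearized
form is negative at $P_*$. Take $\psi\in C_c^\infty$ close to $P_*$. For large $n$, the linearized form at $P_n$ is negative
at the odd function $\psi(x-z_n)-\psi(-x-z_n)$. This contradicts (a).

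So the $P_n$ tend to zero at infinity uniformly in $n$. By the equation, a subsequence converges in $H^1$, and the limit lies in
$\mathcal P$. Thus every curve extends to the whole of $[0,1)$. There is only one point of $\mathcal P$ at $\sigma=0$, so
$\mathcal P$ is a single analytic curve $\sigma\mapsto P_\sigma$.

(e) \emph{The exceptional set.} We have $M(c)=c^{3/2}\|P_\sigma\|^2$, and $\|P_\sigma\|^2$ is analytic on $[0,1)$ with value
$6$ at $\sigma=0$. Hence $M'$ and $I'$ are analytic on $(1,\infty)$, with $M'\sim9c^{1/2}$ and $I'\sim3c^{-1/2}$ as
$c\to\infty$. Their zeros are therefore isolated and bounded. \qed

\end{document}
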